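\documentclass[12pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\an}[1]{|#1|_*}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Net}{\mathcal{N}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Cov}{Cov}

\title{Averaged Invariants and Convergence Rates\\ in Correlated Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article proves an algebraic rate of convergence in the shape theorem of first-passage percolation, and in the homogenization of convex Hamilton-Jacobi equations away from the minimum of the effective Hamiltonian, for random media with \emph{long-range correlations}.
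Armstrong and Cardaliaguet described both questions as open.
In place of independence, it suffices that covariances between two balls of radius $s$ at distance $s$ decay like some power of $s$, however small.
The result holds in all dimensions and assumes neither a concentration inequality nor curvature of the limit shape.
Its proof rests on \emph{averaged invariants}, an induction principle resembling Platzer's differential game invariants, whose premise only has to hold in expectation and at a finite scale.
\end{abstract}

\section{Introduction}

\emph{Travel times} in a random medium measure the least cost $T(x,y)$ of moving from $x$ to $y$.
They are the passage times of first-passage percolation, and they represent the solutions of convex Hamilton-Jacobi equations.
Over long distances, $T(x,y)$ approaches a deterministic convex function $\mu(y-x)$.
This fact is called the shape theorem in the first setting \cite{CoxDurrett,Boivin} and homogenization in the second \cite{Souganidis,RT}.
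It needs nothing beyond ergodicity and integrability.

\emph{Convergence rates} have needed much more.
The estimates of Kesten \cite{Kesten} and Alexander \cite{Alexander} for percolation, and those of Armstrong, Cardaliaguet, and Souganidis \cite{ACS} for Hamilton-Jacobi equations, start from a martingale concentration inequality, which uses exact independence of distant regions.
Armstrong and Cardaliaguet \cite[Sect.\,1.1]{AC18} single out the resulting problem.
They call it ``completely open'' to obtain quantitative results, even for first-order equations, under any assumption allowing long-range correlations, and they point to the same well-known gap for the shape theorem.

The difficulty is one-sided.
An upper bound on $T$ needs just one good path, and averaging along one path works under weak decorrelation.
A lower bound has to hold for all paths.
There are exponentially many, while a mixing assumption with polynomial errors cannot show that an event is exponentially unlikely.

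The verification of differential games faces a similar quantifier over all controls.
Platzer's \emph{differential game invariants} \cite{Platzer} remove it by induction.
Instead of solving the game, they check a local inequality for a witness function and conclude that the witness keeps its sign for an unbounded time.
Their companions, \emph{differential game variants}, establish reachability from uniform local progress.
A similar division of labor appears here for random media.
The lower bound $T(0,x)\geq p\cdot x$ says that the cost spent so far, minus $p\cdot x$, stays nonnegative.
The pointwise premise for this invariant is false in a random medium, whose fastest regions violate it.
The main point of this article is that the induction remains sound when its premise holds \emph{on average}, with a small margin.

For an algebraic rate, the number of scales at which the premise is checked must not grow as the margin shrinks.
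This is achieved by measuring the margin in a norm adapted to a thin cap of the unknown limit shape.
In that norm, improving an error $b$ to $b/2$ is a problem of fixed precision, whatever the size of $b$ and whether the shape is round, flat, or pointed.

\paragraph{Contributions}
The main result is an algebraic rate for travel times in algebraically decorrelated media (Theorem~\ref{thm:main}), with its consequences for Hamilton-Jacobi equations (Theorem~\ref{thm:HJ}).
The main tool is the soundness of averaged invariants, uniformly in the precision (Theorem~\ref{thm:sound}).
The exponent obtained is small and depends on the medium.
Viscous and nonconvex equations are not covered.

\section{Preliminaries}\label{sec:prelim}

Fix a dimension $d\geq1$ and put $m=50d$.
The closed Euclidean ball is $B(x,s)$, with $B_s=B(0,s)$, and $[x]$ is a point of $\Z^d$ nearest to $x$.
The $L^k$ norm of a random variable is $\|\cdot\|_k$.
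Maxima are estimated by
\begin{equation}\label{eq:max}
\big\|\max_{i\leq N}|Y_i|\big\|_m\leq N^{1/m}\max_{i\leq N}\|Y_i\|_m .
\end{equation}
Positive constants $c,C$ depend only on $d$ and the law of the medium, and may change from line to line.

A function is \emph{sublinear} if it is convex and positively homogeneous of degree one.
For a sublinear $g:\R^d\to\R$ and any $z_0$, there is a $p$ with $p\cdot z\leq g(z)$ for all $z$ and with equality at $z_0$.
Such a $p$ \emph{supports} $g$ at $z_0$.
If $f:\Z^d\to\R$ is subadditive and $|f(z)|\leq C|z|$, then $\lim_n f(nz)/n$ extends to a sublinear function $\mu$ on $\R^d$, and $0\leq f(z)-\mu(z)=o(|z|)$.
John's theorem \cite{John} states that, for every convex body $\mathcal K\subset\R^d$, there are a point $a$ and an ellipsoid $E$ centered at $0$ with $a+E\subseteq\mathcal K\subseteq a+dE$.

The \emph{$s$-skeleton} $x_0,\dots,x_k$ of a path starts at its initial point and ends at its final point, with $x_{i+1}$ being the last point of the path in $B(x_i,s)$.
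Thus, $|x_{i+1}-x_i|\leq s$, with equality except possibly in the last step.
The points $x_0,\dots,x_{k-1}$ have mutual distances at least $s$, so at most $C\Gamma^d$ of them lie in any ball of radius $\Gamma s$, for $\Gamma\geq1$.

\section{Correlated Media}\label{sec:media}

This section introduces one model for both percolation and Hamilton-Jacobi equations, states the main result, and transfers decorrelation from the medium to its travel times.

\subsection{Travel Times}

The state space $X$ is either $\R^d$ or the union of the nearest-neighbor edges of $\Z^d$.
A \emph{medium} is a random running cost $\sigma(x,v)$, positively homogeneous of degree one in $v$, whose law is invariant under $\Z^d$-translations.
If $X=\R^d$, then $\sigma$ is continuous.
On the lattice, $\sigma(x,v)=\tau_e|v|$ for $x$ on the edge $e$.
A \emph{path} is a Lipschitz curve $\xi$ in $X$, and its \emph{cost} is $\int\sigma(\xi,\xi')$.
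The \emph{travel time} $T(x,y)$ is the infimum of the costs of paths from $x$ to $y$.
It satisfies the triangle inequality but need not be symmetric.
The \emph{time constant} $\mu$ is the sublinear limit of $\E T(0,z)$ from Sect.\,\ref{sec:prelim}.
For $z\in\Z^d$, let $\Xi_z$ be the supremum of $|\sigma(x,v)|$ over $x\in X\cap(z+[-1,1]^d)$ and $|v|=1$.

\begin{definition}[Types of media]\label{def:types}
A medium is of \emph{percolation type} if $\sigma\geq0$, $\|\Xi_0\|_{4m}<\infty$, and $\mu(z)>0$ for all $z\neq0$.
It is of \emph{Hamiltonian type} if $X=\R^d$ and, for some constant $\Lambda$, almost surely $|\sigma(x,v)|\leq\Lambda|v|$ and every closed path costs at least its length divided by $\Lambda$.
\end{definition}

Percolation type permits weights that vanish or are unbounded, and $\mu>0$ says that the limit shape $\{\mu\leq1\}$ is bounded.
Hamiltonian type permits negative costs.
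In that case $\mu(z)+\mu(-z)\geq2|z|/\Lambda$, so $\mu$ is the support function of a convex body with an interior point $p_0$.
Subtracting $p_0\cdot v$ from $\sigma$ changes neither $T(x,y)-\mu(y-x)$ nor the form of any assumption.
For both types it can, thus, be assumed that
\begin{equation}\label{eq:basic}
c|z|\leq\mu(z)\leq C|z|,\qquad T(x,y)\geq-C|y-x|,\qquad \|T(0,z)\|_{4m}\leq C|z|\quad(z\in\Z^d).
\end{equation}

\subsection{Decorrelation}

The distance of two realizations $\sigma,\tilde\sigma$ on a set $U$ is a supremum over $x\in X\cap U$ and $|v|=1$.
For Hamiltonian type, it is the supremum of $|\sigma-\tilde\sigma|$.
For percolation type, it is the supremum of $|\log(\sigma/\tilde\sigma)|\in[0,\infty]$, where $0/0=1$.
An \emph{observable on $U$} is a measurable function of the restriction of $\sigma$ to $U$ that takes values in $[-1,1]$ and is $1$-Lipschitz for this distance.

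\begin{definition}[Algebraic decorrelation]\label{def:dec}
A medium is \emph{algebraically decorrelated} if there are $\gamma\in(0,1]$ and $C$ such that
\[
|\Cov(F,G)|\leq Cs^{-\gamma}
\]
for all $s\geq1$, all $|x-x'|\geq3s$, and all observables $F$ on $B(x,s)$ and $G$ on $B(x',s)$.
\end{definition}

This condition is implied by a bound $Cs^{-\gamma}$ on the strong mixing coefficient of the two balls.
The restriction to Lipschitz observables, as in \cite{DL}, admits further examples.

\begin{example}[Gaussian weights]\label{ex:gauss}
Let $\phi$ be a stationary centered Gaussian field on $\Z^d$ with $|\Cov(\phi_0,\phi_z)|\leq C|z|^{-\gamma}$, such as the free field for $d\geq3$.
Let $\tau_{\{x,y\}}=f(\phi_x,\phi_y)$, where $f$ is symmetric, $\inf f>0$, and $\log f$ is Lipschitz.
This medium is of percolation type.
The gradient of an observable with respect to $\phi$ is bounded in $\ell^1$.
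By Gaussian interpolation, $|\Cov(F,G)|$ is at most a constant times the largest $|\Cov(\phi_x,\phi_y)|$ between the two sets of sites involved.
Hence, the medium is algebraically decorrelated.
\end{example}

The quantity to be estimated is
\[
\Err(R)=\sup\{|T(x,y)-\mu(y-x)| : x,y\in X\cap B_R\}.
\]

\begin{theorem}[Algebraic rate]\label{thm:main}
For every algebraically decorrelated medium of percolation type or Hamiltonian type, there are $\kappa>0$ and $C$ such that
\[
\|\Err(R)\|_m\leq CR^{1-\kappa}\quad\text{for all }R\geq1,
\]
and almost surely $\Err(R)=O(R^{1-\kappa})$.
For percolation type, almost surely for all large $t$,
\[
\{y\in X:\mu(y)\leq t-t^{1-\kappa}\}\subseteq\{y\in X:T(0,y)\leq t\}\subseteq\{y\in X:\mu(y)\leq t+t^{1-\kappa}\}.
\]
\end{theorem}

\begin{remark}
The exponent has to depend on $\gamma$.
In Example~\ref{ex:gauss}, take $d=1$, covariances comparable to $(1+|z|)^{-\gamma}$ with $\gamma<1$, and $f(u,v)=3+\tanh u+\tanh v$.
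Gaussian integration by parts against $\sum_{x=0}^R\phi_x$ shows that $T(0,R)$ has standard deviation at least $cR^{1-\gamma/2}$.
\end{remark}

A medium as in Theorem~\ref{thm:main} is fixed until the end of Sect.\,\ref{sec:rates}.

\subsection{Locality}

\begin{lemma}[Confinement]\label{lem:confine}
After decreasing $\gamma$, the following holds.
For each $K\geq1$ there is a $C_K$ such that, for all $s,n\geq1$ and $w\in\Z^d$, outside an event of probability at most $C_Kn^ds^{-\gamma}$, every path between two points of $B(w,2ns)$ of cost less than $Kns$ stays in $B(w,C_Kns)$ and has an $s$-skeleton with at most $C_Kn$ steps.
\end{lemma}
\begin{proof}
For Hamiltonian type, closing the path with a segment shows that its length is at most $\Lambda(K+4\Lambda)ns$, which gives both claims.

For percolation type, Lemma~\ref{lem:crossing} in Appendix~\ref{app:crossing} says, after decreasing $\gamma$, that outside probability $Cs^{-\gamma}$ every path that starts in $B(w,s)$ and whose endpoints have distance $s$ costs at least $cs$.
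(This is trivial if the weights are bounded away from $0$.)
Used at scale $CKns$, it confines the path.
Used at scale $s$ on $C(Kn)^d$ balls covering the confining ball, it bounds the number of steps.
\end{proof}

An \emph{$(\ell,K)$-statistic at $(w,s)$} is a function of the array $\big(\min(T(x,y)/s,K)\big)_{x,y\in X\cap B(w,2s)}$ that takes values in $[-1,1]$ and is $\ell$-Lipschitz for the supremum norm on arrays.

\begin{lemma}[Decorrelation of travel times]\label{lem:dec}
For each $K\geq1$ there is a $\Gamma_K$ such that $(\ell,K)$-statistics $F$ at $(w,s)$ and $G$ at $(w',s)$, with $w,w'\in\Z^d$, $s\geq1$, and $|w-w'|\geq\Gamma_Ks$, satisfy
\[
|\Cov(F,G)|\leq\Gamma_K(1+\ell)^2s^{-\gamma}.
\]
\end{lemma}
\begin{proof}
Recompute the arrays using only paths in the open balls of radius $2C_Ks$ around $w$ and $w'$.
By Lemma~\ref{lem:confine}, this changes $F$ or $G$ with probability at most $2C_Ks^{-\gamma}$.
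The new arrays are $CK$-Lipschitz functions of the medium in these balls.
For Hamiltonian type, this is because paths of cost less than $Ks$ have length at most $CKs$.
For percolation type, it is because media at distance $\delta$ have costs within a factor $e^\delta$ of each other.
After division by $1+CK\ell$, the new $F$ and $G$ are observables, and Def.\,\ref{def:dec} applies.
\end{proof}

\section{Averaged Invariants}\label{sec:rule}

This section states the induction principle behind Theorem~\ref{thm:main}.
Regard travel as a game in which one player chooses $v$, the position follows $x'=v$, and the cost follows $t'=\sigma(x,v)$.
The differential game invariant \cite{Platzer} for the witness $t-p\cdot x$ then reads
\[
\frac{\forall x\,\forall v\quad\sigma(x,v)\geq p\cdot v}{\forall x\,\forall y\quad T(x,y)\geq p\cdot(y-x)}
\]
Its premise sees only the cheapest parts of the medium, so it is far from characterizing $\mu$.
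The averaged rule is formulated relative to the precision that has already been achieved.
Let
\[
\err(s)=\max\{\|T(0,z)-\mu(z)\|_m : z\in\Z^d,\ |z|\leq s\}.
\]
By \eqref{eq:basic}, multiplying $\sigma$ by a constant ensures $\err(s)\leq s$ for all $s>0$.
Put $\alpha=\gamma/(10m)$.

\begin{definition}[Admissible pairs]\label{def:adm}
A scale $r$ and a precision $b$ form an \emph{admissible pair} if $r\geq r_*$, $r^{-\alpha}\leq b\leq1$, and
\[
\err(s)\leq bs\max\big(1,(r/s)^{1/10}\big)\quad\text{for all }s>0 .
\]
The constant $r_*$ is fixed below.
\end{definition}

Every pair $(r,1)$ with $r\geq r_*$ is admissible.
Admissible pairs satisfy $b^{-2}\leq s^{\gamma/2}$ for all $s\geq r$.

Call $p\in\R^d$ a \emph{subslope} if $p\cdot z\leq\mu(z)$ for all $z$, which implies $|p|\leq C$.
For an admissible pair $(r,b)$ and a subslope $p$, define the \emph{reduced travel time} $D$ and a sublinear function $\Phi$ by
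\[
D(x,y)=\frac{T(x,y)-p\cdot(y-x)}{b},\qquad \Phi(z)=\frac{\mu(z)-p\cdot z}{b}+|z| .
\]
Then $D$ satisfies the triangle inequality, $|z|\leq\Phi(z)\leq C|z|/b$, and
\begin{equation}\label{eq:D}
D(x,y)=\Phi(y-x)-|y-x|+\frac{T(x,y)-\mu(y-x)}{b}.
\end{equation}

\begin{lemma}[Adapted norm]\label{lem:norm}
There are a norm $\an{\cdot}$ and a vector $a$ with $\an a\leq d$ such that
\[
|z|\leq\an z\leq2d\,\Phi(z)\leq C|z|/b,\qquad\text{and}\qquad\Phi(sa+z)\leq s\ \text{ whenever }\an z\leq s .
\]
\end{lemma}
\begin{proof}
Apply John's theorem to $\mathcal K=\{\Phi\leq1\}$ and let $\an\cdot$ have unit ball $E$.
The last claim is $a+E\subseteq\mathcal K$.
Since $0\in\mathcal K\subseteq a+dE$, it follows that $\an a\leq d$ and $\mathcal K\subseteq2dE$.
Since $a+E\subseteq B_1$ and $E=-E$, also $E\subseteq B_1$.
\end{proof}

Rounding errors $\an{x-[x]}$ are at most $\rho=C/b$.
Fix $r_*\geq\sqrt d$ so large that $r\geq2\rho$ for all admissible pairs.
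Balls for $\an\cdot$ are called \emph{adapted balls}.
They can be very thin, but their covering numbers are those of any norm.
\emph{No constant below depends on $r$, $b$, or $p$.}
Put $\theta_*=1/(4d)$.

The proof rule of \emph{averaged invariants} is
\begin{equation}\tag{AI}\label{AI}
\frac{\forall z\in\Z^d\cap B_{Mr}\quad\E T(0,z)\geq p\cdot z+\theta b\an z}
{\forall z\in\R^d\quad\mu(z)\geq p\cdot z+\tfrac12\theta b\an z}
\end{equation}

\begin{theorem}[Averaged invariants]\label{thm:sound}
For every $\theta\in(0,\theta_*/2]$ there are $M$ and $r_0$ such that rule \eqref{AI} is sound for all admissible pairs $(r,b)$ with $r\geq r_0$ and all subslopes $p$.
That is, its premise implies its conclusion.
\end{theorem}

Subadditivity bounds $\mu$ from above by expectations at a finite scale.
Rule \eqref{AI} bounds it from below.
It is essential that $M$ does not depend on $b$.

\section{Soundness Proof}\label{sec:sound}

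The proof connects arbitrary points to lattice points (Sect.\,\ref{sec:variants}), which gives a first bound on violations of the invariant (Sect.\,\ref{sec:violations}).
The premise makes these violations small at one scale (Sect.\,\ref{sec:averaging}), and an induction carries this to unboundedly large scales (Sect.\,\ref{sec:induction}--\ref{sec:soundAI}).
Throughout, $(r,b)$ is admissible and $p$ is a subslope.

\subsection{Variants}\label{sec:variants}

Moving across an adapted ball of radius $s$ can have reduced cost of order $s/b$.
By Lemma~\ref{lem:norm}, the cost is only of order $s$ if the move also makes progress along $a$.
Such moves can halve the distance to a target again and again, so this distance serves as a variant.

\begin{lemma}[Variants]\label{lem:variant}
Let $s\geq r$ and $w\in\R^d$.
Let $w^\pm\in\Z^d$ be any points with $\an{w^\pm-(w\pm8sa)}\leq s$.
Then $\an{w^\pm-w}\leq Cs$, and
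\[
V_s(w)=\sup\big\{\max\big(0,D(w^-,x),D(x,w^+)\big) : x\in X,\ \an{x-w}\leq s\big\}
\]
satisfies $\|V_s(w)\|_m\leq Cs$.
\end{lemma}
\begin{proof}
Put $s_j=2^{-j}s$ and choose $J\geq1$ with $\rho\leq s_J<2\rho$.
For $j\leq J$, take an $s_j$-net for $\an\cdot$ of the adapted ball of radius $s$ around $w$, with at most $C2^{jd}$ points.
For $j=0$, take $\{w\}$.
Let $\pi_j(x)$ be a net point nearest to $x$.
Put $x_0=w^+$ and $x_j=[\pi_j(x)+8s_ja]$ for $j\geq1$.
Then
\[
\an{x_j-x_{j+1}-8s_{j+1}a}\leq2(s_j+s_{j+1})=6s_{j+1},
\]
so $|x_j-x_{j+1}|\leq\Phi(x_j-x_{j+1})\leq4s_j$ by Lemma~\ref{lem:norm}.
As $x$ varies, there are at most $C4^{jd}$ pairs $(x_{j+1},x_j)$.
Hence, \eqref{eq:max}, \eqref{eq:D}, and admissibility give
\[
\big\|\sup_xD(x_{j+1},x_j)_+\big\|_m\leq4s_j+C4^{jd/m}\err(4s_j)/b\leq Cs\,2^{j(1/25+1/10-1)} .
\]
These bounds sum to at most $Cs$.
Finally, $|x-x_J|\leq C/b$, so $D(x,x_J)\leq Cb^{-2}(1+\max\Xi_z)$, where the maximum is over $z\in\Z^d\cap B(w,Cs)$.
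This has $L^m$ norm at most $Cs^{2\alpha+d/m}\leq Cs$.
The triangle inequality now bounds $D(x,w^+)$.
For $D(w^-,x)$, traverse the points $w^-$ and $[\pi_j(x)-8s_ja]$ in the order of increasing $j$.
The displacements are again within $6s_{j+1}$ of $8s_{j+1}a$.
\end{proof}

Unless specified otherwise, $w^\pm=[w\pm8sa]$.
If $\an{x-u}\leq s$ and $\an{y-v}\leq s$, then
\begin{equation}\label{eq:sandwich}
D(u^-,v^+)-V_s(u)-V_s(v)\leq D(x,y)\leq D(u^+,v^-)+V_s(u)+V_s(v).
\end{equation}

\begin{corollary}[Uniform error]\label{cor:uniform}
For $r_*\leq s\leq R$,
\[
\|\Err(R)\|_m\leq C(R/s)^{2d/m}\big(s+\err(CR)\big).
\]
\end{corollary}
\begin{proof}
Use the pair $(r_*,1)$ and $p=0$, for which $D=T$ and $\an\cdot$ is comparable to $|\cdot|$.
Cover $B_R$ by $C(R/s)^d$ adapted balls of radius $s$, and combine \eqref{eq:sandwich}, \eqref{eq:max}, and the Lipschitz continuity of $\mu$.
\end{proof}

\subsection{Violations}\label{sec:violations}

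For $s\geq r$, $\theta\in[0,\theta_*]$, and $w\in\Z^d$, the \emph{violation} of the invariant near $w$ at scale $s$ is
\[
W_{s,\theta}(w)=\frac1s\sup\big\{\theta\an{y-x}-D(x,y) : x,y\in X,\ \an{x-w}\leq s,\ |y-x|\leq s\big\}.
\]
It is nonnegative, as $x=y$ is allowed, and nondecreasing in $\theta$.
Its law is that of $W_{s,\theta}=W_{s,\theta}(0)$.
Since $b\an z\leq C|z|$ and $|p|\leq C$, there is a constant $K_0\geq1$ such that, for all $s>0$,
\begin{equation}\label{eq:K0}
|y-x|\leq s\ \text{ and }\ T(x,y)\geq K_0s\quad\text{imply}\quad D(x,y)\geq\theta_*\an{y-x}.
\end{equation}
So truncating $T$ at $K_0s$ does not change $W_{s,\theta}(w)$.
Any $[-1,1]$-valued $\ell$-Lipschitz function of $W_{s,\theta}(w)$ is, thus, an $(\ell/b,K_0)$-statistic at $(w,s)$.

Let $\Net_s$ be a maximal subset of $\Z^d$ with mutual adapted distances greater than $s/2$.
The adapted balls of radius $s$ around its points cover $\R^d$.
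For $t\geq1$, every adapted ball of radius $ts$ contains at most $Ct^d$ points of $\Net_s$.

\begin{lemma}[Tails of violations]\label{lem:tails}
$\Prob(W_{s,\theta}>t)\leq Ct^{-49d}$ for all $t\geq1$.
\end{lemma}
\begin{proof}
Consider $x,y$ as in the definition of $W_{s,\theta}(w)$, and $u\in\Net_s$ with $\an{y-u}\leq s$.
Then $|u-w|\leq3s$.
The lattice vector $z=u^+-w^-$ has $|z|\leq Cs$ and is within adapted distance $Cs$ of both $y-x$ and $u-w$.
By \eqref{eq:sandwich}, \eqref{eq:D}, and $\Phi(z)\geq2\theta_*\an z$,
\[
\theta\an{y-x}-D(x,y)\leq-\theta_*\an{u-w}+sZ_u ,
\]
where $sZ_u=Cs+V_s(w)+V_s(u)+|T(w^-,u^+)-\mu(z)|/b$.
Lemma~\ref{lem:variant} and admissibility give $\|Z_u\|_m\leq C$.
Consequently,
\[
\Prob(W_{s,\theta}(w)>t)\leq\sum_{u\in\Net_s}C\big(t+\theta_*\an{u-w}/s\big)^{-m}\leq Ct^{d-m}.\qedhere
\]
\end{proof}

\subsection{Averaging}\label{sec:averaging}

For $z\in\Z^d$ with $|z|\geq r$, the normalized \emph{bias} is
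\[
\beta(z)=\frac{\E T(0,z)-\mu(z)}{b|z|}\in[0,1].
\]
By subadditivity, $\beta(nz)\leq\beta(z)$ for positive integers $n$.
Travel times concentrate whenever this inequality is nearly an equality.

\begin{lemma}[Averaging]\label{lem:average}
For every $\zeta>0$ there are an integer $n\geq2$ and an $r_0$ such that, if $r\geq r_0$, all $z\in\Z^d$ with $|z|\geq r$ satisfy
\begin{align}
\E\big(T(0,nz)-n\E T(0,z)\big)_+&\leq\zeta\,bn|z|,\label{eq:av1}\\
\E\big|T(0,nz)-\E T(0,nz)\big|&\leq2\big(\zeta+\beta(z)-\beta(nz)\big)\,bn|z|.\label{eq:av2}
\end{align}
\end{lemma}
\begin{proof}
Let $s=|z|$ and $Y_i=\big(T(iz,(i+1)z)-\mu(z)\big)/(bs)$, so $\|Y_i\|_m\leq1$.
Let $\tilde Y_i$ be the truncation of $Y_i$ to $[-K,K]$, where $K\geq1$.
Then $\E|Y_i-\tilde Y_i|\leq1/K$, and $\tilde Y_i/K$ is a $(1/b,K')$-statistic at $(iz,s)$ with $K'=K+C$.
The covariance of $\tilde Y_i$ and $\tilde Y_j$ is always at most $1$.
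By Lemma~\ref{lem:dec}, it is at most $4K^2\Gamma_{K'}s^{-\gamma/2}$ if $|i-j|\geq\Gamma_{K'}$.
Thus,
\[
\E\Big|\frac1n\sum_{i=0}^{n-1}(Y_i-\E Y_i)\Big|\leq\frac2K+\Big(\frac{2\Gamma_{K'}+1}{n}+4K^2\Gamma_{K'}r^{-\gamma/2}\Big)^{1/2}.
\]
This is at most $\zeta$ after choosing $K$, then $n$, then $r_0$.
The triangle inequality for $T$ gives \eqref{eq:av1}.
Inequality \eqref{eq:av2} follows from \eqref{eq:av1}, since $\E|Y-\E Y|=2\E(Y-\E Y)_+$ for integrable $Y$.
\end{proof}

\begin{lemma}[Induction start]\label{lem:start}
For all $\theta\in(0,\theta_*/2]$ and $\eta\in(0,1)$ there are $M$ and $r_0$ with the following property.
If $r\geq r_0$ and the premise of \eqref{AI} holds, then $\Prob(W_{s,\theta}>\eta)\leq\eta$ for some $s\geq r$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:tails}, there is an $A\geq1$ with $\Prob(W_{s,\theta_*}>\theta_*A/2)\leq\eta/2$ for all $s\geq r$.
Outside this event, pairs with $\an{y-x}\geq As$ make no positive contribution to $W_{s,\theta}$, because $\theta\leq\theta_*/2$.
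The other pairs lie in the adapted ball of radius $(A+1)s$ around $0$.

Let $\delta,\zeta\in(0,1)$ be chosen later.
Cover the adapted ball of radius $(A+1)r/\delta$ by adapted balls of radius $r$ whose centers form a subset $U$ of that ball with at most $C(A/\delta)^d$ points.
For $u,v\in U$, put $u^\pm=[u\pm8ra]$ and $z_{uv}=v^+-u^-$.
Let $P=C(A/\delta)^{2d}$ bound the number of pairs.
Call a pair \emph{long} if $|z_{uv}|\geq r$.

Take $n$ and $r_0$ from Lemma~\ref{lem:average} for $\zeta$.
The sum of $\beta(n^jz_{uv})$ over all long pairs lies in $[0,P]$, and each term is nonincreasing in $j$.
Hence, there is a $j$ with $1\leq j\leq\lceil P/\zeta\rceil$ such that
\[
\beta(n^{j-1}z_{uv})-\beta(n^jz_{uv})\leq\zeta\quad\text{for all long pairs}.
\]
Put $s=n^jr/\delta$.
All $|n^jz_{uv}|$ are at most $CAs$, which is at most $Mr$ for $M=CAn^{\lceil P/\zeta\rceil}/\delta$.
Let $\Delta_{uv}$ be the absolute deviation of $D(n^ju^-,n^jv^+)$ from its mean.
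For long pairs, \eqref{eq:av2} gives $\E\Delta_{uv}\leq CA\zeta s$.
For the other pairs, $|n^jz_{uv}|\leq\delta s$ and admissibility give $\|\Delta_{uv}\|_m\leq2\delta s$.

The adapted balls of radius $\delta s=n^jr$ around the points $n^ju$ cover the adapted ball of radius $(A+1)s$.
Lemma~\ref{lem:variant} applies to them with the lattice points $n^ju^\pm$.
The premise says $\E D(n^ju^-,n^jv^+)\geq\theta\an{n^jz_{uv}}$.
So \eqref{eq:sandwich} shows that all $x,y\in X$ in the large ball satisfy
\[
\theta\an{y-x}-D(x,y)\leq C\delta s+2\max_uV_{\delta s}(n^ju)+\max_{u,v}\Delta_{uv}.
\]
By \eqref{eq:max}, the expectation of the right-hand side is at most $C\big(P^{1/m}\delta+PA\zeta\big)s$.
Since $2d/m<1$, choosing first $\delta$ and then $\zeta$ makes this at most $\eta^2s/2$.
Markov's inequality concludes the proof.
\end{proof}

\subsection{Induction}\label{sec:induction}

The induction step adds up the invariant along the skeleton of a path.
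A single cluster of violations does little harm, since a skeleton visits it only a bounded number of times.
Two distant violations are unlikely by decorrelation.

\begin{lemma}[Induction step]\label{lem:step}
Let $s\geq r$, $\theta\in[0,\theta_*/2]$, $h>0$, and let $n,Q\geq1$ be real.
Outside an event of probability at most
\begin{equation}\label{eq:pi}
C(nQ)^{2d}\Big(Q^{-49d}+\Prob(W_{s,\theta}>h)^2+(1+1/h)^2b^{-2}s^{-\gamma}\Big),
\end{equation}
the following hold:
\begin{enumerate}
\item $W_{ns,\theta}\leq C(h+Q/n)$.
\item $W_{ns,\theta-2h}\leq CQ/n$, provided $2h\leq\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_1\geq1$ be the constant of Lemma~\ref{lem:confine} for $K_0$, and put $L=6C_1nQ/\theta_*$.
Consider three conditions:
\begin{enumerate}
\item[(a)] Every path between points of $B_{2ns}$ of cost less than $K_0ns$ has an $s$-skeleton with at most $C_1n$ steps.
\item[(b)] $W_{s,\theta_*}(w)\leq Q\max\big(1,\an w/(Ls)\big)$ for all $w\in\Net_s$.
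\item[(c)] Any two points $w\in\Net_s$ with $\an w\leq3Ls$ and $W_{s,\theta}(w)>2h$ have Euclidean distance less than $\Gamma_{K_0}s$.
\end{enumerate}
Condition (a) fails with probability at most $Cn^ds^{-\gamma}$.
Summing Lemma~\ref{lem:tails} over $\Net_s$ shows that (b) fails with probability at most $CL^dQ^{-49d}$.
For (c), apply Lemma~\ref{lem:dec} to $\psi(W_{s,\theta}(w))$, where $\psi$ is $0$ below $h$, is $1$ above $2h$, and is linear in between, and sum over at most $CL^{2d}$ pairs.
Altogether, the probability that a condition fails is bounded by \eqref{eq:pi}.

Assume (a)--(c), and let $x,y\in X$ with $\an x\leq ns$ and $|y-x|\leq ns$.
By \eqref{eq:K0}, only the case $T(x,y)<K_0ns$ matters.
Take any path from $x$ to $y$ of cost less than $K_0ns$, with $s$-skeleton $x_0,\dots,x_k$, so $k\leq C_1n$.
Put
\[
\Sigma=\sum_{i<k}D(x_i,x_{i+1}),\qquad S=\sum_{i<k}\an{x_{i+1}-x_i}\geq\max\big(\an{y-x},(k-1)s\big).
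\]
The infimum of $\Sigma$ over these paths is $D(x,y)$, so it suffices to bound $\Sigma$ from below.
Choose $w_i\in\Net_s$ with $\an{x_i-w_i}\leq s$.
Then $\an{w_i}\leq ns+S+s\leq3\max(S,Ls)$.

If $S\geq Ls$, then (b) and the choice of $L$ give
\[
\Sigma\geq\theta_*S-3kQS/L\geq\theta_*S/2\geq\theta\an{y-x}.
\]
If $S<Ls$, then (b) gives $W_{s,\theta}(w_i)\leq3Q$ for all $i<k$.
By (c), the points $x_i$ with $W_{s,\theta}(w_i)>2h$ lie in one Euclidean ball of radius $(\Gamma_{K_0}+1)s$, so there are at most $C$ of them.
Treating the last step like these exceptional steps,
\[
\Sigma\geq\theta S-2h(k-1)s-CQs .
\]
The first claim follows from $k\leq C_1n$, and the second from $(k-1)s\leq S$.
\end{proof}

\subsection{Soundness of Averaged Invariants}\label{sec:soundAI}

\begin{proof}[Proof of Theorem~\ref{thm:sound}]
Let $n_0$ be large, depending on $\theta$ and the medium, and put
\[
n_k=2^kn_0,\qquad h_k=n_k^{-1/4},\qquad\theta_0=\theta,\qquad\theta_{k+1}=\theta_k-2h_k .
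\]
For large $n_0$, all $\theta_k\geq\theta/2$, and $n_0^{\gamma/2}\geq2^{9d}$.
Take $M$ and $r_0$ from Lemma~\ref{lem:start} for $\eta=n_0^{-4d}$, and increase $r_0$ so that $r_0^{\gamma/2}\geq n_0^{9d}$.
Assume the premise of \eqref{AI}.
Let $s_0$ be the scale provided by Lemma~\ref{lem:start}, and put $s_{k+1}=n_ks_k$.
Then $s_k^{\gamma/2}\geq n_k^{9d}$ for all $k$.
The claim is that, for all $k$,
\begin{equation}\label{eq:persist}
\Prob(W_{s_k,\theta_k}>h_k)\leq n_k^{-4d}.
\end{equation}
This holds for $k=0$.
If it holds for $k$, use the second part of Lemma~\ref{lem:step} with $s_k,\theta_k,h_k,n_k$ and $Q=n_k^{1/2}$.
It gives $W_{s_{k+1},\theta_{k+1}}\leq Cn_k^{-1/2}\leq h_{k+1}$ outside probability
\[
Cn_k^{3d}\big(n_k^{-24d}+n_k^{-8d}+n_k^{1/2}s_k^{-\gamma/2}\big)\leq Cn_k^{-5d}\leq n_{k+1}^{-4d},
\]
again because $n_0$ is large. This proves \eqref{eq:persist}.

For a unit vector $v$, let $z_k=[s_kv/2]$.
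By \eqref{eq:persist}, with probability tending to $1$,
\[
T(0,z_k)\geq p\cdot z_k+\tfrac12\theta b\an{z_k}-bh_ks_k .
\]
The variables $T(0,z_k)/s_k$ are bounded below by \eqref{eq:basic}, and their expectations tend to $\mu(v)/2$.
Hence, $\mu(v)\geq p\cdot v+\frac12\theta b\an v$.
\end{proof}

\section{Convergence Rates}\label{sec:rates}

This section shows that increasing the scale by a fixed factor halves the error.
Rule \eqref{AI} reduces the bias, averaging then reduces the error in $L^1$, and a gain of integrability returns to $L^m$.

\subsection{Bias}

If the bias stayed large, rule \eqref{AI} would prove that $\mu$ lies strictly above one of its own supporting linear functions.

\begin{lemma}[Small bias]\label{lem:bias}
For every $\delta\in(0,1/2]$ there are $M$ and $r_0$ such that, for admissible $(r,b)$ with $r\geq r_0$, all $z\in\Z^d$ with $|z|\geq Mr$ satisfy $\beta(z)\leq C\delta$.
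\end{lemma}
\begin{proof}
For every subslope $p$, \eqref{eq:basic} and Lemma~\ref{lem:norm} give
\begin{equation}\label{eq:margin}
\frac{\mu(z)+(1+\delta b)\,p\cdot z}{2}-p\cdot z
=\frac{1-\delta b}{2}\big(\mu(z)-p\cdot z\big)+\frac{\delta b}{2}\mu(z)
\geq c\delta b\,\Phi(z)\geq\theta b\an z ,
\end{equation}
for some $\theta\in(0,\theta_*/2]$ depending only on $\delta$ and the medium.
Let $M_1,r_0$ be given by Theorem~\ref{thm:sound} for this $\theta$.
Define
\[
g(z)=\min\Big\{\sum_it_i\,\E T(0,z_i) : t_i\geq0,\ z_i\in\Z^d\cap B_{M_1r},\ \sum_it_iz_i=z\Big\}.
\]
This function is sublinear, $g\geq\mu$, and $g(z)\leq\E T(0,z)$ on $\Z^d\cap B_{M_1r}$.

Let $1+t$ be the maximum of $g/\mu$ on the unit sphere, attained at $v$, and suppose $t>\delta b$.
Choose $p$ such that $(1+t)p$ supports $g$ at $v$.
Then $p$ supports $\mu$ at $v$.
For $z\in\Z^d\cap B_{M_1r}$, the expectation $\E T(0,z)$ is at least $\mu(z)\geq p\cdot z$ and at least $(1+t)\,p\cdot z$.
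So it is also at least $(1+\delta b)\,p\cdot z$.
By \eqref{eq:margin}, the premise of \eqref{AI} holds.
Its conclusion gives $\mu(v)>p\cdot v$, a contradiction.
Therefore, $g\leq(1+\delta b)\mu$.

Now let $z\in\Z^d$.
The linear program defining $g(z)$ has an optimal solution with at most $d$ nonzero coefficients $t_i$.
The remainder $y=\sum_i(t_i-\lfloor t_i\rfloor)z_i$ lies in $\Z^d$ and has $|y|\leq dM_1r$.
By admissibility and sublinearity of $\mu$,
\[
\E T(0,y)\leq\mu(y)+bdM_1r\leq\sum_i(t_i-\lfloor t_i\rfloor)\,\E T(0,z_i)+bdM_1r .
\]
Subadditivity yields $\E T(0,z)\leq g(z)+bdM_1r\leq\mu(z)+C\delta b|z|+bdM_1r$.
Take $M=dM_1/\delta$.
\end{proof}

\subsection{Integrability}

\begin{lemma}[Gain of integrability]\label{lem:gain}
If $(r,b)$ is admissible and $z\in\Z^d$ has $|z|\geq\max(r,r_*^2)$, then
\[
\|T(0,z)-\mu(z)\|_{m+1}\leq Cb|z| .
\]
\end{lemma}
\begin{proof}
Write $R=|z|$ and $Y=T(0,z)-\mu(z)$.
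For $1\leq t\leq b^{-10/11}$, put $s=R/t$ and $b'=bt^{1/10}$, so $tb'\leq1$.
Since $t\leq1/b\leq R^\alpha$, it follows that $s\geq R^{1/2}\geq r_*$.
The pair $(R,b)$ is admissible, and Def.\,\ref{def:adm} then shows that $(s,b')$ is admissible.
By the choice of $\alpha$,
\begin{equation}\label{eq:mixsmall}
(b')^{-2}s^{-\gamma}\leq b^{-2}R^{-\gamma/2}\leq b^{5m-2}\leq t^{-2m}.
\end{equation}

For the lower tail, let $p$ support $\mu$ at $z$.
Apply the first part of Lemma~\ref{lem:step} to the pair $(s,b')$ with $\theta=0$, $n=h=t$, and $Q=t^2$.
By Lemma~\ref{lem:tails} and \eqref{eq:mixsmall}, outside probability $Ct^{6d-98d}$,
\[
-Y\leq b'R\,W_{R,0}\leq Ct^{11/10}bR .
\]

For the upper tail, put $k=\lceil t\rceil$, $z_i=[iz/k]$, and
\[
Y_i=\frac{T(z_i,z_{i+1})-\mu(z_{i+1}-z_i)}{b's}\qquad(0\leq i<k).
\]
Then $|z_{i+1}-z_i|\leq2s$ and $\|Y_i\|_m\leq2$.
Let $\psi$ be $0$ below $t$, $1$ above $2t$, and linear in between.
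As $tb'\leq1$, the variable $\psi(Y_i)$ is a $(1/b',K)$-statistic at $(z_i,s)$ for a constant $K$.
By Markov's inequality, Lemma~\ref{lem:dec}, and \eqref{eq:mixsmall}, the following holds outside probability $Ct^{2-2m}$.
All $Y_i\leq t^2$, and any two points $z_i$ with $Y_i>2t$ are closer than $\Gamma_Ks$.
There are then at most $C$ such indices, so $\sum_iY_i\leq Ct^2$ and
\[
Y\leq b's\sum_iY_i+Ck\leq Ct^{11/10}bR .
\]

With $u=t^{11/10}$, the two bounds give
\[
\Prob(|Y|>C_2ubR)\leq Cu^{-80d}\qquad\text{for }1\leq u\leq1/b
\]
and a constant $C_2$.
As $m+1<80d$, the event $|Y|\leq C_2R$ contributes at most $C(bR)^{m+1}$ to $\E|Y|^{m+1}$.
By H\"older's inequality and \eqref{eq:basic}, its complement contributes at most
\[
CR^{m+1}\big(b^{80d}\big)^{1-(m+1)/(4m)}\leq CR^{m+1}b^{59d}\leq C(bR)^{m+1}.\qedhere
\]
\end{proof}

\subsection{Iteration}

\begin{lemma}[Halving]\label{lem:halving}
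There are $M\geq2$ and $r_0$ such that, for admissible $(r,b)$ with $r\geq r_0$,
\[
\err(R)\leq bR/2\qquad\text{for all }R\geq Mr .
\]
\end{lemma}
\begin{proof}
Vectors with $|z|\leq R/2$ are covered by admissibility, so let $R/2<|z|\leq R$ and $Y=T(0,z)-\mu(z)$.
Fix a small $\delta$, and take $n$ from Lemma~\ref{lem:average} for $\zeta=\delta$.
Put $z'=[z/n]$, so $|z-nz'|\leq n\sqrt d$.
For large $M$ and $r_0$, both \eqref{eq:av1} and Lemma~\ref{lem:bias} apply to $z'$.
Together with \eqref{eq:basic} and $bR\geq R^{1-\alpha}$, they give
\[
\E Y_+\leq\big(\delta+\beta(z')\big)bn|z'|+Cn\leq C\delta bR .
\]
Since $\E Y\geq0$, also $\|Y\|_1\leq2\E Y_+\leq C\delta bR$.
Interpolation with Lemma~\ref{lem:gain} yields
\[
\|Y\|_m\leq\|Y\|_1^{1/m^2}\|Y\|_{m+1}^{1-1/m^2}\leq C\delta^{1/m^2}bR .
\]
The constant $C$ does not depend on $\delta$, so a small $\delta$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
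Take $M$ and $r_0\geq r_*$ from Lemma~\ref{lem:halving}, and put $M'=\max(2^{10}M,2^{1/\alpha})$.
If $(r,b)$ is admissible and $r\geq r_0$, then $(M'r,b/2)$ is admissible.
Indeed, $b/2\geq(M'r)^{-\alpha}$.
The bound on $\err(s)$ for $s\geq Mr$ is Lemma~\ref{lem:halving}.
For $s\leq Mr$, it follows from $(M'r/s)^{1/10}\geq2\max(1,(r/s)^{1/10})$.

Starting from $(r_0,1)$, all pairs $((M')^jr_0,2^{-j})$ are admissible.
Thus, $\err(R)\leq CR^{1-\kappa_0}$ with $\kappa_0=\log2/\log M'$.
Corollary~\ref{cor:uniform} with $s=R^{1-\kappa_0}$ gives $\|\Err(R)\|_m\leq CR^{1-\kappa_0/2}$.
Markov's inequality and the Borel-Cantelli lemma along $R=2^j$ show that almost surely $\Err(R)=O(R^{1-\kappa_0/4})$, since $\Err$ is nondecreasing.
In particular, $T(0,y)=\mu(y)+O(\mu(y)^{1-\kappa_0/4})$ as $|y|\to\infty$.
All claims follow with $\kappa=\kappa_0/5$.
\end{proof}

\section{Hamilton-Jacobi Embeddings}\label{sec:HJ}

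This section embeds convex Hamilton-Jacobi equations into the media of Sect.\,\ref{sec:media}.
Let $H(x,p)$ be an $\R^d$-stationary ergodic random Hamiltonian that is convex in $p$.
Assume that, uniformly in the realization, $H$ is bounded and Lipschitz on each set $\R^d\times B_N$, and $\inf_xH(x,p)\to\infty$ as $|p|\to\infty$.
Let $u^\varepsilon$ be the viscosity solution of
\[
u^\varepsilon_t+H(x/\varepsilon,\nabla u^\varepsilon)=0,\qquad u^\varepsilon(x,0)=u_0(x),
\]
with Lipschitz $u_0$.
Almost surely, $u^\varepsilon$ converges locally uniformly to the solution $u$ of $u_t+\bar H(\nabla u)=0$ with the same initial value, where $\bar H$ is deterministic, convex, and coercive \cite{Souganidis,RT}.

For $\lambda>\min\bar H$, let $T_\lambda$ and $\mu_\lambda$ be the travel time and time constant of the medium
\[
\sigma_\lambda(x,v)=\max\{q\cdot v : H(x,q)\leq\lambda\}.
\]
Two facts from the qualitative theory are used.
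First, $H(x,\nabla w)\leq\lambda$ almost surely has a Lipschitz subsolution on $\R^d$, and $\mu_\lambda$ is the support function of $\{\bar H\leq\lambda\}$ \cite{AS}.
Second, for Lipschitz $f$, the function $\min_{|y|=R}\big(f(y)+T_\lambda(y,\cdot)\big)$ is a viscosity solution of $H(x,\nabla w)=\lambda$ in the interior of $B_R$ \cite{FS05}.

Call $H$ \emph{algebraically decorrelated} if, for every $N$, Def.\,\ref{def:dec} holds for functions of $H$, where the distance of two realizations on $U$ is $\sup_{U\times B_N}|H-\tilde H|$.
Put
\[
\Delta_\varepsilon=\sup\{|u^\varepsilon(x,t)-u(x,t)| : |x|\leq1,\ 0\leq t\leq1\}.
\]

\begin{theorem}[Algebraic homogenization]\label{thm:HJ}
Let $H$ be as above and algebraically decorrelated. Assume one of the following:
\begin{enumerate}
\item $u_0(x)=p\cdot x$ with $\bar H(p)>\min\bar H$.
\item $H$ is positively homogeneous of degree one in $p$, and $u_0$ is any Lipschitz function.
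\end{enumerate}
Then there are $\kappa>0$ and $C$, depending on the law of $H$ and on $u_0$, such that $\|\Delta_\varepsilon\|_m\leq C\varepsilon^\kappa$ for $\varepsilon\leq1$, and almost surely $\Delta_\varepsilon=O(\varepsilon^\kappa)$.
\end{theorem}
\begin{proof}
Let $\lambda>\lambda'>\min\bar H$, and let $B_N$ contain all sets $\{H(x,\cdot)\leq\lambda\}$.
The existence of a subsolution at level $\lambda'$ implies that all sets $\{H(x,\cdot)\leq\lambda'\}$ are nonempty and that closed paths have nonnegative $\sigma_{\lambda'}$-cost.
Lipschitz continuity of $H$ gives $\sigma_\lambda\geq\sigma_{\lambda'}+c|v|$.

Next, let $|H(x,\cdot)-\tilde H(\tilde x,\cdot)|\leq\delta\leq\lambda-\lambda'$ on $B_N$, for two realizations and two points.
Take $q$ with $H(x,q)\leq\lambda$, and move it the fraction $\delta/(\lambda-\lambda')$ of the way to a point where $H(x,\cdot)\leq\lambda'$.
By convexity, the result lies in $\{\tilde H(\tilde x,\cdot)\leq\lambda\}$.
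So $\sigma_\lambda$ is Lipschitz in $x$ and in $H$ for $|v|=1$.
It is, thus, an algebraically decorrelated medium of Hamiltonian type.
By Theorem~\ref{thm:main}, it suffices to show $\Delta_\varepsilon\leq C\varepsilon\,\Err(C/\varepsilon)$ for a suitable $\lambda$.

In the first case, take $\lambda=\bar H(p)$.
Then $p$ lies on the boundary of $\{\bar H\leq\lambda\}$, so it supports $\mu_\lambda$ at some unit vector $v$.
For $x\in B_R$, this gives $\min_{|y|=R}\big(p\cdot y+\mu_\lambda(x-y)\big)=p\cdot x$, the minimum being attained where $x-y$ is a nonnegative multiple of $v$.
Hence,
\[
w(x)=\min_{|y|=R}\big(p\cdot y+T_\lambda(y,x)\big)\quad\text{satisfies}\quad|w(x)-p\cdot x|\leq\Err(R)\ \text{ on }B_R .
\]
Both $w(x)-\lambda t$ and $u^1$ solve the equation with $\varepsilon=1$ inside $B_R$, and both have deterministic Lipschitz bounds.
Comparison with finite speed of propagation gives $|u^1(x,t)-p\cdot x+\lambda t|\leq2\Err(R)$ for $|x|+Ct\leq R$.
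Now use $u^\varepsilon(x,t)=\varepsilon u^1(x/\varepsilon,t/\varepsilon)$.

In the second case, $c|p|\leq H\leq C|p|$. Take $\lambda=1$.
The control formulas for the two equations are
\[
u^\varepsilon(x,t)=\min\{u_0(y):\varepsilon T_1(y/\varepsilon,x/\varepsilon)\leq t\},\qquad u(x,t)=\min\{u_0(y):\mu_1(x-y)\leq t\}.
\]
For $|x|,t\leq1$, both constraint sets contain $x$ and lie in $B_C$.
With $\delta=\varepsilon\,\Err(C/\varepsilon)$, the first one lies between $\{\mu_1(x-\cdot)\leq t-\delta\}$ and $\{\mu_1(x-\cdot)\leq t+\delta\}$.
Their Hausdorff distance is, therefore, at most $C\delta$.
\end{proof}

The restriction $\bar H(p)>\min\bar H$ cannot be dropped.
At the minimum of $\bar H$, convergence can be arbitrarily slow even for a finite range of dependence \cite{ACS}.

\section{Related Work}

The shape theorem is due to Cox and Durrett \cite{CoxDurrett} for general independent weights and to Boivin \cite{Boivin} for ergodic ones.
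For independent weights, Kesten \cite{Kesten} proved algebraic rates, which Alexander \cite{Alexander} improved to errors of order $R^{1/2}\log R$.
Those exponents are much better than the one obtained here.
The decomposition of a long vector into a few short ones at the end of Lemma~\ref{lem:bias} is in the spirit of Alexander's convex hull approximation.
Rates for particular dependent models can be obtained from their special structure, as Higuchi and Zhang \cite{HZ} did for the planar Ising model.
For general correlated weights, the closest works \cite{DG,AP} use renormalization to prove positivity of the time constant.
Appendix~\ref{app:crossing}, and the use of summable losses in Sect.\,\ref{sec:soundAI}, follow that standard pattern.

Error estimates for Hamilton-Jacobi equations with a finite range of dependence are known for level-set convex equations \cite{ACS}, convex viscous equations \cite{AC15}, positively homogeneous and star-shaped Hamiltonians \cite{AC18,FS17}, and oriented differential games \cite{DSZ}.
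All of them rely on martingale concentration.
Without convexity, ergodicity alone does not even give convergence \cite{Ziliotto}.
Theorems~\ref{thm:main} and~\ref{thm:HJ} appear to be the first rates for these problems that assume only a decay of covariances.

For uniformly elliptic problems, Armstrong and Smart \cite{ASm} derived algebraic rates by controlling fluctuations through the defect of subadditivity, and Armstrong and Mourrat \cite{AM} extended this to general mixing conditions.
Inequality \eqref{eq:av2} and the plan of halving the error over a bounded number of scales are counterparts of their method.
That method depends on uniform convexity, which is not known for limit shapes and can fail.
The adapted norm replaces it.
Normalizing sections of a convex function by John's ellipsoid is familiar from Caffarelli's work on the Monge-Amp\`ere equation \cite{Caffarelli}.

Differential game invariants and variants are due to Platzer \cite{Platzer}.
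They concern deterministic games with two players and have pointwise premises.
Rule \eqref{AI} treats one player, but tolerates a premise that fails at random places.

\section{Conclusions and Future Work}

Any algebraic decay of correlations yields an algebraic rate in the shape theorem and, above the minimal energy level, in convex first-order homogenization.
The proof replaces concentration of measure by an invariant that is checked on average and then propagated by induction.
Measuring violations in a norm adapted to the limit shape makes this check equally expensive at every precision.

The best exponent $\kappa$ for a given $\gamma$ remains undetermined, and the moment of order $200d$ in Def.\,\ref{def:types} is certainly more than is needed.
Viscous equations would require a substitute for the skeleton of a path.
For games with two players, the effective Hamiltonian need not be convex, and it is not clear what should take the place of the adapted norm.

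\appendix
\section{Crossing Costs}\label{app:crossing}

This appendix proves the estimate used in Lemma~\ref{lem:confine}.
From the preceding sections it uses only Corollary~\ref{cor:uniform}, whose proof does not involve decorrelation.
For $w\in\Z^d$, let $s\chi_s(w)$ be the infimum of the costs of paths that start in $B(w,s)$ and whose endpoints have distance $s$.
Write $\chi_s=\chi_s(0)$.

\begin{lemma}[Crossing costs]\label{lem:crossing}
For an algebraically decorrelated medium of percolation type, there is a $\gamma'>0$ such that $\Prob(\chi_s<c)\leq Cs^{-\gamma'}$ for all $s\geq1$.
\end{lemma}
\begin{proof}
The first step is qualitative.
Fix $z\in\Z^d\setminus\{0\}$ and $\delta>0$.
By dominated convergence, there are an integer $n$ and a ball such that the least cost $Y$ of a path from $0$ to $nz$ within that ball has $\E Y\leq n\mu(z)+n\delta$.
Truncations of $Y$ are constant multiples of observables.
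By Def.\,\ref{def:dec}, the averages of the translates of $Y$ by multiples of $nz$ therefore converge to $\E Y$ in $L^1$.
As $\delta$ was arbitrary, $\E(T(0,kz)/k-\mu(z))_+\to0$ as $k\to\infty$.
Since $\E T(0,kz)\geq k\mu(z)$, it follows that $T(0,kz)/k\to\mu(z)$ in $L^1$, and in $L^m$ by \eqref{eq:basic}.
Every long lattice vector $y$ is within $\delta|y|$ of a multiple of one of finitely many $z$.
So \eqref{eq:basic} gives $\err(R)=o(R)$, and Corollary~\ref{cor:uniform} gives $\|\Err(R)\|_m=o(R)$.
Put $a_0=\frac12\min_{|v|=1}\mu(v)$.
Since $\chi_s\geq2a_0-\Err(2s)/s$, this proves $\Prob(\chi_s<a_0)\to0$.

The second step is a renormalization.
As $\sigma\geq0$, paths can be stopped when they first reach distance $s$ from their start.
So $\chi_s(w)$ depends only on the medium in $B(w,2s)$, and $\log\chi_s(w)$ is $1$-Lipschitz in it.
Cover $B_{2ns}$ by $Cn^d$ balls $B(w,s)$ with $w\in\Z^d$.
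The $s$-skeleton of a stopped path in the definition of $\chi_{ns}$ has at least $n-1$ steps of length $s$.
Suppose that no two centers at distance at least $6s$ both have $\chi_s(w)<ae^{-1/n}$, where $a>0$.
Then all but $C$ of these steps cost at least $ae^{-1/n}s$.
Applying Def.\,\ref{def:dec} to an $n$-Lipschitz cutoff of $\log\chi_s(w)$ gives
\begin{equation}\label{eq:renorm}
\Prob\big(\chi_{ns}<a(1-C_3/n)\big)\leq Cn^{2d}\big(\Prob(\chi_s<a)^2+n^2s^{-\gamma}\big)
\end{equation}
for a constant $C_3$.

Put $\nu=\gamma/(8d+2)\leq1/10$ and
\[
n_{k+1}=n_k^{1+\nu},\qquad s_{k+1}=n_ks_k,\qquad a_{k+1}=a_k(1-C_3/n_k).
\]
Choose first $n_0$ and then $s_0$ large.
Then all $a_k\geq a_0/2$, and the two statements
\[
n_k^{8d+2}\leq s_k^\gamma,\qquad\Prob(\chi_{s_k}<a_k)\leq n_k^{-4d}
\]
hold for $k=0$.
They pass from $k$ to $k+1$, the first by the choice of $\nu$, and the second because \eqref{eq:renorm} gives the bound $Cn_k^{-6d}\leq n_{k+1}^{-4d}$.

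Finally, let $s_{k+1}\leq s<s_{k+2}$, so $n_k\leq s/s_k\leq n_k^3$.
Cover $B_{2s}$ by $Cn_k^{3d}$ balls $B(w,s_k)$.
Outside probability $Cn_k^{-d}$, all of them have $\chi_{s_k}(w)\geq a_0/2$, and then $\chi_s\geq a_0/4$.
Since $s_k\leq s_0n_k^{1/\nu}$, also $s\leq s_0n_k^{3+1/\nu}$.
The claim follows with $\gamma'=d/(3+1/\nu)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alexander} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.
\bibitem{AP} S.~Andres and A.~Pr\'evost. First passage percolation with long-range correlations and applications to random Schr\"odinger operators. \emph{Ann. Appl. Probab.} 34, 2024.
\bibitem{AC15} S.~Armstrong and P.~Cardaliaguet. Quantitative stochastic homogenization of viscous Hamilton-Jacobi equations. \emph{Comm. Partial Differential Equations} 40, 2015.
\bibitem{AC18} S.~Armstrong and P.~Cardaliaguet. Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions. \emph{J. Eur. Math. Soc.} 20, 2018. arXiv:1504.02045.
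\bibitem{ACS} S.~Armstrong, P.~Cardaliaguet, and P.~E. Souganidis. Error estimates and convergence rates for the stochastic homogenization of Hamilton-Jacobi equations. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{AM} S.~Armstrong and J.-C. Mourrat. Lipschitz regularity for elliptic equations with random coefficients. \emph{Arch. Ration. Mech. Anal.} 219, 2016.
\bibitem{ASm} S.~Armstrong and C.~K. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
\bibitem{AS} S.~Armstrong and P.~E. Souganidis. Stochastic homogenization of level-set convex Hamilton-Jacobi equations. \emph{Int. Math. Res. Not.}, 2013.
\bibitem{Boivin} D.~Boivin. First passage percolation: the stationary case. \emph{Probab. Theory Related Fields} 86, 1990.
\bibitem{Caffarelli} L.~A. Caffarelli. Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation. \emph{Ann. of Math.} 131, 1990.
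\bibitem{CoxDurrett} J.~T. Cox and R.~Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. \emph{Ann. Probab.} 9, 1981.
\bibitem{DSZ} A.~Davini, R.~Saona, and B.~Ziliotto. Stochastic homogenization of HJ equations: a differential game approach. arXiv:2406.18404.
\bibitem{DG} V.~Dewan and D.~Gayet. Random pseudometrics and applications. Preprint, 2020.
\bibitem{DL} P.~Doukhan and S.~Louhichi. A new weak dependence condition and applications to moment inequalities. \emph{Stochastic Process. Appl.} 84, 1999.
\bibitem{FS05} A.~Fathi and A.~Siconolfi. PDE aspects of Aubry-Mather theory for quasiconvex Hamiltonians. \emph{Calc. Var. Partial Differential Equations} 22, 2005.
\bibitem{FS17} W.~M. Feldman and P.~E. Souganidis. Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations. \emph{J. Math. Pures Appl.} 108, 2017.
\bibitem{HZ} Y.~Higuchi and Y.~Zhang. On the speed of convergence for two-dimensional first passage Ising percolation. \emph{Ann. Probab.} 28, 2000.
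\bibitem{John} F.~John. Extremum problems with inequalities as subsidiary conditions. In \emph{Studies and Essays Presented to R.~Courant}. Interscience, 1948.
\bibitem{Kesten} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{Platzer} A.~Platzer. Differential hybrid games. \emph{ACM Trans. Comput. Log.} 18, 2017. arXiv:1507.04943.
\bibitem{RT} F.~Rezakhanlou and J.~E. Tarver. Homogenization for stochastic Hamilton-Jacobi equations. \emph{Arch. Ration. Mech. Anal.} 151, 2000.
\bibitem{Souganidis} P.~E. Souganidis. Stochastic homogenization of Hamilton-Jacobi equations and some applications. \emph{Asymptot. Anal.} 20, 1999.
\bibitem{Ziliotto} B.~Ziliotto. Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample. \emph{Comm. Pure Appl. Math.} 70, 2017.
\end{thebibliography}

\end{document}
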